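\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}

\begin{document}
\title{\bf Global well-posedness beyond the Trudinger--Moser threshold for Schr\"odinger equations on the disc and on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing Schr\"odinger equation
\[
i\partial_tu+\Delta u=\bigl(e^{4\pi|u|^2}-1\bigr)u
\]
on a compact surface, with the Dirichlet condition if there is a boundary. Data with Hamiltonian $H(u_0)>1$ are supercritical in the sense of [J. Colliander, S. Ibrahim, M. Majdoub and N. Masmoudi, JHDE 2009], and global well-posedness in this range has been an open problem. We solve it on the unit disc, for all data in $H^1_0$ and without symmetry. On an arbitrary smooth compact surface, we prove that at a finite maximal time $T$ the weak limit $u_T$ of the solution must satisfy
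\[
0<H(u_T)\le H(u_0)-3 .
\]
Consequently the problem is globally well posed for $H(u_0)\le3$, and every datum generates a global forward solution with at most $H(u_0)/3$ singular times.
\end{abstract}

\section{Introduction}

In two dimensions, a bound on the Dirichlet energy controls every power of a function, and the borderline growth is exponential. For a bounded domain $\Omega\subset\R^2$, the inequality of Trudinger \cite{Tr} and Moser \cite{Mo} reads
\begin{equation}\label{TM}
\sup_{u\in H^1_0(\Omega),\ \|\nabla u\|_2\le1}\int_\Omega e^{4\pi|u|^2}dx<\infty .
\end{equation}
On any larger ball of $H^1_0(\Omega)$ the supremum is infinite, as Moser's truncated logarithms show. For evolution equations with this growth, criticality is therefore decided by the size of the energy.

Following the small data theory of Nakamura and Ozawa \cite{NO}, Colliander, Ibrahim, Majdoub and Masmoudi \cite{CIMM} studied the problem
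\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\bigl(e^{4\pi|u|^2}-1\bigr)u,\qquad u(0)=u_0,
\end{equation}
whose Hamiltonian is
\[
H(u)=\|\nabla u\|_2^2+\frac1{4\pi}\int\bigl(e^{4\pi|u|^2}-1-4\pi|u|^2\bigr)dx .
\]

\begin{proposition}[\cite{CIMM}]
If $u_0\in H^1(\R^2)$ and $H(u_0)\le1$, then \eqref{NLS} has a unique solution in $C(\R;H^1(\R^2))$. Among data with $H(u_0)>1$, the solution map is not uniformly continuous on bounded subsets of $H^1(\R^2)$.
\end{proposition}

\begin{remark}
The second assertion does not exclude global existence, uniqueness or continuous dependence. In this paper, well-posedness means these three properties.
\end{remark}

The range $H(u_0)>1$ is called supercritical, and the interest of positive results there is pointed out in \cite[Remark 1.1]{CIMM}. The scattering theorems of \cite{IMMN,BIP} remain within $H(u_0)\le1$. For the corresponding wave equation, Struwe \cite{St} proved global regularity at every energy, by an argument which depends on finite speed of propagation. On domains and compact surfaces there is a further obstacle, because waves do not escape and may focus repeatedly. Power nonlinearities are treated in this setting in \cite{BG,BGT,An,BSS}. To our knowledge, the literature contains no global theorem for \eqref{NLS} covering all data below some energy level greater than $1$.

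Throughout, $\Omega$ is a smooth compact Riemannian surface, with or without boundary, and $\Delta$ is its Dirichlet Laplacian. Smooth bounded planar domains are included. If there is no boundary, then $H^1_0=H^1$. A \emph{solution} on an interval $I$ is a function $u\in C(I;H^1_0)$ satisfying the equation in $H^{-1}$. Our first theorem removes the energy restriction on the disc.

\begin{theorem}\label{Tdisc}
Let $\Omega$ be the unit disc. For every $u_0\in H^1_0$, problem \eqref{NLS} has a unique solution $u\in C(\R;H^1_0)$. It conserves $\|u\|_2$ and $H(u)$, and it depends continuously on $u_0$ in $C([-T,T];H^1_0)$ for every $T$. If $u_0\in H^2\cap H^1_0$, then $u\in L^\infty_{\rm loc}(\R;H^2)$.
\end{theorem}

On a general surface, we show that a singularity costs at least three times the Trudinger--Moser energy.

\begin{theorem}\label{Tgen}
Let $\Omega$ be arbitrary. Every $u_0\in H^1_0$ generates a unique maximal solution of \eqref{NLS}. If its forward lifespan $T$ is finite, then $u(t)\rightharpoonup u_T$ in $H^1_0$ as $t\uparrow T$, and
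\[
0<H(u_T)\le H(u_0)-3 .
\]
All conclusions of Theorem \ref{Tdisc} hold on $\Omega$ for data with $H(u_0)\le3$.
\end{theorem}

\begin{theorem}\label{Tweak}
Let $\Omega$ and $u_0\in H^1_0$ be arbitrary. There is exactly one weakly continuous map $u:[0,\infty)\to H^1_0$ with $u(0)=u_0$ which is a solution on each interval $[T_i,T_{i+1})$ of some finite partition $0=T_0<\dots<T_k<T_{k+1}=\infty$. One can take $k\le H(u_0)/3$.
\end{theorem}

We do not decide whether singular times actually occur on some surface when $H(u_0)>3$.

The proofs have three ingredients.

First, in Sec.~3 we prove a Morawetz estimate which holds at every energy. It says that the nonlinearity at amplitudes $4\pi|u|^2>\lambda$ is small on average over time intervals much longer than $e^{-\lambda}$. The estimate is of interaction type, as in \cite{CKSTT}, and is averaged over scales, as in \cite{Do}. Its weight is the normalized energy density of $u$ at a single scale, which allows it to follow a moving Moser profile.

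Second, in Sec.~4 we show that the energy cannot leave its lowest frequencies. The following heuristic explains the threshold. A Moser profile of energy $E$ made of frequencies above $\Lambda$ reaches the critical amplitude only at frequency $\Lambda^{E/(E-1)}$, so it acts for a time $\Lambda^{-2E/(E-1)}$. Suppose it can form at most $\Lambda^{2\gamma}$ times. When $E<1+1/\gamma$, the total duration is $o(\Lambda^{-2})$, which is too short to affect the frequency $\Lambda$. Every surface admits $\gamma=\frac12$, and Theorems \ref{Tgen} and \ref{Tweak} follow in Sec.~5.

Third, in Sec.~6 we prove that the disc admits every $\gamma>0$, by estimating exponential sums over the zeros of Bessel functions.

The closest work in our geometric setting is the recent paper of Longmou-Moffo and Sy \cite{LS}, which follows Casteras and Monsaingeon \cite{CM}. They construct a continuous global $H^1$ flow for the same equation on compact surfaces, on a set of full measure for a specially designed invariant measure. They also give evidence that this set contains supercritical data. The theorems above are deterministic and apply to every datum in the stated range.

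\section{Linear estimates and a logarithmic inequality}

Let $(\mu_k,e_k)$ be the eigenvalues and orthonormal eigenfunctions of $-\Delta$. The heat semigroup is sub-Markovian. For $0<\tau\le1$, it and its kernel $p_\tau$ satisfy the classical bounds
\begin{equation}\label{heat}
p_\tau(x,y)\le\frac C\tau e^{-c\,d(x,y)^2/\tau},\quad
p_\tau(x,x)\le\frac1{4\pi\tau}+C,\quad
\|\nabla e^{\tau\Delta}\|_{\infty\to\infty}\le\frac C{\sqrt\tau}.
\end{equation}
See \cite[Ch.~IV]{LSU} for the first and third bounds. The second follows by comparison with a closed surface containing $\Omega$. We put
\[
S_\sigma=\exp(e^{-\sigma}\Delta),\qquad\sigma\ge0 .
\]
The norms of $S_\sigma$ from $L^1$ to $L^2$, from $L^2$ to $L^\infty$ and from $L^2$ to $H^1_0$ are $O(e^{\sigma/2})$. Integrating $\Delta e^{\tau\Delta}v$ in $\tau$, and using duality when $q=1$, we obtain for $v\in H^1_0$
\begin{equation}\label{smooth}
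\begin{gathered}
\|(1-e^{\tau\Delta})v\|_q\le C\sqrt\tau\,\|\nabla v\|_q\quad(q=1,2),\\
\sqrt\tau\,\|\nabla e^{\tau\Delta}v\|_\infty\le C\|v\|_{H^1}.
\end{gathered}
\end{equation}
For $a<b$, the symbol of $S_b-S_a$ is $\mu\int_{e^{-b}}^{e^{-a}}e^{-\tau\mu}d\tau\ge0$. Cauchy--Schwarz in the eigenfunction expansion and the diagonal bound in \eqref{heat} give
\begin{equation}\label{block}
\|(S_b-S_a)v\|_\infty^2\le\frac{b-a+Ce^{-a}}{4\pi}\,\bigl\langle-\Delta v,(S_b-S_a)v\bigr\rangle .
\end{equation}
This is where the constant $4\pi$ of \eqref{TM} enters. In particular, using density for the second assertion,
\begin{equation}\label{sqrt}
\|S_\sigma v\|_\infty\le C\sqrt{1+\sigma}\,\|v\|_{H^1},\qquad
\|S_\sigma v\|_\infty=o(\sqrt\sigma)\ \text{ for fixed }v .
\end{equation}

The next lemma is proved in the Appendix.

\begin{lemma}\label{Ldisp}
If $0<\tau\le1$ and $|t|\le\tau^{5/6}$, then $\|e^{(\tau+it)\Delta}\|_{1\to\infty}\le C(\tau+|t|)^{-1}$.
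\end{lemma}

We also use the Hal\'asz--Montgomery inequality \cite{Mon}, in the way familiar from \cite{Bo}. Let $V(t)$ be smoothing operators, and suppose $|V(t_i)f(x_i)|\ge L$ for $1\le i\le m$. Summing these values with suitable unimodular coefficients and applying Cauchy--Schwarz gives
\begin{equation}\label{HM}
m^2L^2\le\|f\|_2^2\sum_{i,l}\|V(t_i)V(t_l)^*\|_{1\to\infty}.
\end{equation}

For dyadic $\Lambda\ge2$, let $\Pi_\Lambda$ be the spectral projection onto $\Lambda/2<\sqrt\mu\le\Lambda$, and let $\Pi_1$ be the projection onto $\mu\le1$. For $0<\gamma\le\frac12$, we say that $\Omega$ has property $(P_\gamma)$ if there is $p\in[2,\infty)$ such that
\[
\int_0^1\|e^{it\Delta}\Pi_\Lambda f\|_\infty^p\,dt\le C\Lambda^{p-2+2\gamma}\|f\|_2^p
\qquad\text{for all }\Lambda\text{ and }f .
\]
Estimates with $\gamma=\frac12$ are due to \cite{BGT,BSS}. We need a short time version. We derive it from the spectral cluster bound
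\begin{equation}\label{cluster}
\|\mathbf 1_{[m,m+1)}(\sqrt{-\Delta})\|_{2\to8}\le C(1+m)^{1/4},
\end{equation}
due to Sogge \cite{So} for closed surfaces and to Smith and Sogge \cite{SS} for surfaces with boundary. A related argument for waves appears in \cite{BLP}.

\begin{lemma}\label{Lshort}
If $p\ge10$ and $|I|\le1/\Lambda$, then $\int_I\|e^{it\Delta}\Pi_\Lambda f\|_\infty^pdt\le C_p\Lambda^{p-2}\|f\|_2^p$. In particular, every $\Omega$ has property $(P_{1/2})$.
\end{lemma}

\begin{proof}
Let $I=[0,1/\Lambda]$, $f=\Pi_\Lambda f$, $\|f\|_2=1$ and $v=e^{it\Delta}f$. Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $[0,1]$ and $\widehat\chi$ compactly supported. Split $f=\sum f_m$ into the clusters of \eqref{cluster}. The time frequency supports of the functions $\chi(\Lambda t)e^{it\Delta}f_m$ have bounded overlap and lie in an interval of length $O(\Lambda^2)$. Bernstein's inequality in $t$, Plancherel's theorem and Minkowski's inequality give
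\[
\|\chi(\Lambda t)v\|_{L^8_{t,x}}^2\le C\Lambda^{3/2}\sum_m\int|\chi(\Lambda t)|^2\|e^{it\Delta}f_m\|_8^2\,dt\le C\Lambda .
\]
By \eqref{heat}, $\|v\|_\infty\le C\Lambda$ and $\|v\|_{W^{1,\infty}}\le C\Lambda^2$. The inequality $\|v\|_\infty^{10}\le C\|v\|_8^8\|v\|_{W^{1,\infty}}^2$ proves the case $p=10$, and the other cases follow from it.
\end{proof}

Part (ii) of the following lemma is a variant of the Brezis--Gallou\"et inequality \cite{BG}.

\begin{lemma}\label{Llog}
Assume $(P_\gamma)$, and put $\alpha=(1-\gamma)/p$ and $[v]=\sup_{k\in\mathbb N_0}e^{\alpha k/2}\|(1-S_k)v\|_\infty$.

{\rm(i)} If $i\partial_tv+\Delta v=G$ on an interval $I\ni t_0$ with $|I|\le1$, then for $0<\tau\le1$
\[
\tau^{-\alpha}\|(1-e^{\tau\Delta})v\|_{L^p(I;L^\infty)}+\|[v]\|_{L^p(I)}
\le C\bigl(\|v(t_0)\|_{H^1_0}+\|G\|_{L^1(I;H^1_0)}\bigr).
\]

{\rm(ii)} There is $\eta_0>0$ such that, for all $\varphi,v\in H^1_0$,
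\[
\|v-\varphi\|_{H^1}\le\eta_0\quad\Longrightarrow\quad e^{2\|v\|_\infty^2}\le C_\varphi(1+[v]).
\]
\end{lemma}

\begin{proof}
The first term in (i) is bounded by Duhamel's formula and the estimate $\sum_\Lambda\min(1,\tau\Lambda^2)\Lambda^{-2\alpha}\le C\tau^\alpha$. Summation over $\tau=e^{-k}$ bounds the second term. For (ii), take $k=\lceil\frac2\alpha\log(1+[v])\rceil$. Then $\|(1-S_k)v\|_\infty\le1$, while $\|S_kv\|_\infty\le C_\varphi+C\eta_0\sqrt k$ by \eqref{sqrt}. It remains to take $\eta_0$ small.
\end{proof}

\section{A Morawetz estimate at large amplitude}

Replacing $u$ by $\sqrt{4\pi}\,e^{-it}u$ turns \eqref{NLS} into
\begin{equation}\label{eq}
i\partial_tu+\Delta u=F(u),\qquad F(u)=e^{|u|^2}u .
\end{equation}
By Trudinger's inequality, $F$ is continuous from $H^1_0$ to every $L^q$ with $q<\infty$. In Sections 3 and 4, $u$ is a solution of \eqref{eq} on $[0,T)$, $T<\infty$, such that
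\begin{equation}\label{bound}
\|u(t)\|_{H^1}^2+\int_\Omega e^{|u(t)|^2}\le\E .
\end{equation}
Constants may depend on $\E$ and $\Omega$. Chebyshev's inequality and \eqref{smooth} give
\begin{equation}\label{cheb}
\bigl|\{|u-S_\sigma u|>1\}\bigr|\le Ce^{-\sigma}.
\end{equation}
We write $F=F(u)$ and define
\[
Q_\lambda(t)=\int_{|u|^2>\lambda}|F|,\qquad
\Gamma_\lambda(t)=\int_{|u|^2>\lambda}|u||F| .
\]

\begin{proposition}\label{Pmor}
Let $0<\delta\le\frac12$. For all large $\lambda$ and all intervals $I\subset[0,T)$ with $|I|\ge e^{-(1-\delta)\lambda}$,
\[
\int_IQ_\lambda\,dt\le C_\delta\,\frac{|I|}\lambda .
\]
\end{proposition}

\begin{proof}
By a limiting argument we may assume that $I$ is compact.

\step1 We construct the multiplier. Let $s\in[s_0,s_1]=[(1-\frac\delta2)\lambda,3\lambda]$, and set
\[
r=e^{-s/2},\quad S=S_s,\quad w=u-Su,\quad z=r\Delta e^{r^2\Delta/2}u,
\]
\[
m=\frac1\lambda+\sum_k\frac{r^2\mu_k}{(1+r^2\mu_k)^2}\,\mu_k|\langle u,e_k\rangle|^2,\qquad
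q=\frac{\Gamma_{(1-\delta)\lambda}}{\sqrt\lambda}.
\]
The spectral theorem gives
\begin{equation}\label{m}
r^{-1}\|w\|_2+\|z\|_2+r^2\|\Delta z\|_2\le C\sqrt m,\qquad\int_{s_0}^{s_1}m\,ds\le3+\E .
\end{equation}
Split $F=F_1+F_2$, where $F_1=F\mathbf 1_{\{|u|^2>(1-\delta)\lambda\}}$. We have $re^{(1-\delta)\lambda/2}\le e^{-\delta\lambda/4}$ and $m\ge1/\lambda$, so \eqref{bound} implies
\begin{equation}\label{split}
\|F_1\|_1\le Cq,\qquad r\|F_2\|_2\le C\sqrt m .
\end{equation}
Define the weight $W=|z|^2/(\|z\|_2^2+\lambda^{-1})$, so that $\|W\|_1\le1$. The equation, \eqref{m} and \eqref{split} give $\|\partial_tz\|_2\le Cr^{-2}(\sqrt m+q)$. Hence
\begin{equation}\label{Wt}
\|\partial_tW\|_1\le2\sqrt\lambda\,\|\partial_tz\|_2\le C\sqrt\lambda\,r^{-2}(\sqrt m+q).
\end{equation}

On a closed surface containing $\Omega$, fix a smooth function $\varrho(x,y)$ which equals the squared distance near the diagonal and is positive off the diagonal. Put $\psi=(r^2+\varrho)^{1/2}$. Near the diagonal, $|\nabla\varrho|^2=4\varrho$ and $\nabla^2\varrho=2\,{\rm Id}+O(\varrho)$, where derivatives are taken in $x$. It follows that, everywhere,
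\[
|\nabla\psi|\le C_0,\quad\nabla^2\psi\ge-C,\quad\Delta\psi\ge\frac1\psi-C,\quad
|\Delta\psi|\le\frac C\psi,\quad|\nabla\Delta\psi|\le\frac C{\psi^2}.
\]
Let $\nu$ be a smooth extension of the outer unit normal, with $\nu=0$ if there is no boundary. Set
\[
X(x)=r\int_\Omega\bigl(\nabla\psi(x,y)-C_0\nu(x)\bigr)W(y)\,dy,\qquad
\omega(x)=\int_\Omega\frac{rW(y)}{\psi(x,y)}\,dy .
\]
Then $X\cdot\nu\le0$ on $\partial\Omega$, and
\begin{equation}\label{X}
\begin{gathered}
|X|\le Cr,\qquad\nabla X\ge-Cr,\qquad|\nabla\dv X|\le C/r,\\
\dv X\ge\omega-Cr,\quad|\dv X|\le C\omega,\quad\|\omega\|_\infty\le1,\quad\|\omega\|_2\le Cr\sqrt\lambda .
\end{gathered}
\end{equation}
Here $\nabla X$ is regarded as a quadratic form. Finally, $\partial_sS_su=-re^{r^2\Delta/2}z$. Cauchy--Schwarz and the Gaussian bound in \eqref{heat} therefore give
\begin{equation}\label{omega}
|\partial_sS_su(x)|^2\le r^2\int p_{r^2/2}(x,y)|z(y)|^2dy\le Cm\,\omega(x).
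\end{equation}

\step2 Let $M=\im\int\bar w\,X\cdot\nabla w$, so that $|M|\le Cr^2$. Since $i\partial_tw+\Delta w=F-SF$, integration by parts yields
\begin{equation}\label{virial}
\begin{aligned}
\frac{dM}{dt}\ge{}&2\re\int\nabla X(\nabla w,\nabla\bar w)
+\re\int w\,\nabla\bar w\cdot\nabla\dv X+\im\int\bar w\,\partial_tX\cdot\nabla w\\
&+\re\int\overline{(F-SF)}\,\bigl(2X\cdot\nabla w+w\dv X\bigr).
\end{aligned}
\end{equation}
Indeed, for finite spectral truncations of $w$ and $F-SF$, this is an identity with the additional term $-\int_{\partial\Omega}X\cdot\nu\,|\partial_\nu w|^2\ge0$. We drop that term and pass to the limit in the time-integrated form, using $w\in C(I;H^1_0)$ and $F\in C(I;L^2)$.

By \eqref{m}--\eqref{X}, the first three terms in \eqref{virial} are bounded below by
\[
-Cr,\qquad-C\sqrt m,\qquad-C\sqrt{\lambda m}\,(\sqrt m+q),
\]
respectively. The contribution of $SF$ has modulus at most $Cr\|SF\|_2\le C(\sqrt m+q)$. Put $P=\re(\bar Fw)$. Since $2\re(\bar F\nabla u)=\nabla(e^{|u|^2}-1)$, the contribution of $F$ equals
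\begin{equation}\label{nonlin}
\int P\dv X-\int(e^{|u|^2}-1)\dv X-2\re\int\bar F\,X\cdot\nabla Su .
\end{equation}
The last integral is $O(\sqrt m+q)$, by \eqref{smooth} and \eqref{split}.

Next, $P\ge|F|(|u|-|Su|)$. Convexity and Jensen's inequality give
\[
P_-\le e^{|Su|^2}\le1+Se^{|u|^2},\qquad\|Su\|_\infty^2\le s+C .
\]
Split $e^{|u|^2}$ at the same level as $F$. The upper part has $L^1$ norm at most $Cq$, and the lower part has $L^2$ norm at most $Ce^{(1-\delta)\lambda/2}$. Since $S$ contracts $L^1$ and $L^2$, \eqref{X} gives
\[
\int\omega\,\bigl(e^{|u|^2}+P_-\bigr)\le C(\sqrt m+q).
\]
Also $r\int P_+\le Cr(\lambda+\Gamma_{(1-\delta)\lambda})\le C(\sqrt m+q)$. Thus \eqref{nonlin} is at least $\int\omega P_+-C(\sqrt m+q)$. As $\lambda m\ge1$, we have proved
\[
\int\omega|F|\,(|u|-|Su|)_+\le\frac{dM}{dt}+C\sqrt{\lambda m}\,(\sqrt m+q).
\]
Integrate in $t$ and $s$, and use \eqref{m} and $\int_{s_0}^{s_1}r^2ds\le|I|$. The result is
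\begin{equation}\label{upper}
\int_I\int_\Omega|F|\int_{s_0}^{s_1}\omega\,(|u|-|S_su|)_+\,ds\,dx\,dt
\le C\sqrt\lambda\int_I\bigl(1+\Gamma_{(1-\delta)\lambda}\bigr)dt .
\end{equation}

\step3 We bound the inner integral from below by a total variation in the logarithmic variable $s$. This is the device of Modica and Mortola \cite{MM}; see \cite[Appendix]{GLR} for its use with a Moser-type functional. Fix $(t,x)$ such that
\[
\lambda<|u|^2\le2\lambda,\qquad|u-S_{s_1}u|\le1,
\]
and let $h(s)=|S_su(t,x)|$. Since $h(s_0)^2\le s_0+C$, we have $|u|-h(s_0)\ge\delta\sqrt\lambda/5$ for large $\lambda$, whereas $|u|-h(s_1)\le1$. By \eqref{m} and \eqref{omega},
\[
c\lambda^{3/2}\le\Bigl(\int_{s_0}^{s_1}|h'|\,(|u|-h)_+^{1/2}ds\Bigr)^2
\le C\int_{s_0}^{s_1}\omega\,(|u|-h)_+\,ds .
\]
By \eqref{cheb}, the points where $|u-S_{s_1}u|>1$ contribute at most $C\lambda e^{-\lambda}$ to $\Gamma_\lambda-\Gamma_{2\lambda}$. With $g(\lambda)=|I|^{-1}\int_I\Gamma_\lambda\,dt$, estimate \eqref{upper} now gives
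\[
g(\lambda)-g(2\lambda)\le C\lambda^{-1/2}\bigl(1+g((1-\delta)\lambda)\bigr).
\]

\step4 The function $g$ is finite and nonincreasing, and it tends to $0$ because $I$ is compact. Summing the last inequality over the levels $2^i\lambda$, we find
\begin{equation}\label{rec}
g(\lambda)\le C\lambda^{-1/2}\bigl(1+g((1-\delta)\lambda)\bigr).
\end{equation}
By \eqref{bound}, $g((1-\delta)\lambda)\le g(\lambda)+\E\lambda$. Absorption in \eqref{rec} gives $g(\lambda)\le C\sqrt\lambda$.

We use these two conclusions with $\delta/3$ in place of $\delta$, at the levels $\lambda_i=(1-\delta/3)^i\lambda$, $i=2,1,0$. This is allowed since $(1-\delta/3)^3\ge1-\delta$. We obtain in turn
\[
g(\lambda_2)\le C\sqrt\lambda,\qquad g(\lambda_1)\le C,\qquad g(\lambda)\le C\lambda^{-1/2}.
\]
The proposition follows from $Q_\lambda\le\lambda^{-1/2}\Gamma_\lambda$.
\end{proof}

We record three consequences. Since $\|F\|_1\le\E\sqrt{2\sigma}+Q_{2\sigma}$, for large $\sigma$ we have
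\begin{equation}\label{F1}
\int_I(1+\|F\|_1)\,dt\le C\sqrt\sigma\,e^{-\sigma}\qquad\text{if }I\subset[0,T),\ |I|\le e^{-\sigma}.
\end{equation}
The equation gives $\|S_s\partial_tu\|_\infty\le Ce^s(1+\|F\|_1)$, and therefore
\begin{equation}\label{frozen}
\|S_s(u(t)-u(t'))\|_\infty\le C\sqrt\sigma\,e^{s-\sigma}\qquad\text{if }|t-t'|\le e^{-\sigma}.
\end{equation}
Finally, $F\in L^1((0,T)\times\Omega)$, so every $\langle u(t),e_k\rangle$ converges as $t\uparrow T$. Hence $u(t)$ has a weak limit $u_T$ in $H^1_0$.

\section{Compactness below the concentration level $1+1/\gamma$}

For $\eps>0$ and $0<\delta<1$, define
\[
\sigma_n=(1-\eps)^{-n},\qquad D_n=S_{\sigma_n}-S_{\sigma_{n-1}},\qquad a_n(t)=\|D_nu(t)\|_\infty .
\]
Note that $\sigma_n-\sigma_{n-1}=\eps\sigma_n$. For a constant $K$, let
\[
B_n=\bigl\{t\in[T/2,T):\ a_n(t)>K,\ \ \|S_{\sigma_{n-1}}u(t)\|_\infty^2\le(1-\delta)\sigma_n\bigr\}.
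\]
We first show that at these times the block $D_nu$ is close to a free wave, and deduce that they are rare.

\begin{lemma}\label{Lrare}
There is $\eps_0=\eps_0(\delta,\E)\le\frac1{20}$ with the following property. For $0<\eps\le\eps_0$ one can choose $K\ge2$ so that, for all large $n$ and all intervals $I$ with $|I|\le e^{-5\sigma_n/6}$, the set $B_n\cap I$ is covered by at most $e^{2\eps\sigma_n}$ intervals of length $e^{-\sigma_n}$.
\end{lemma}

\begin{proof}
Choose $\eps_0$ with $\sqrt{1-\delta}+2\sqrt{\E\eps_0}<\sqrt{1-2\eps_0}$. Write $\sigma=\sigma_n$ and $\lambda=(1-2\eps)\sigma$.

\step1 We claim that
\begin{equation}\label{quiet}
\int_{t-\tau}^tQ_\lambda\,dt'\le\frac{C\tau}\sigma\qquad
\text{for }t\in B_n,\quad e^{-\sigma}\le\tau\le2e^{-5\sigma/6}.
\end{equation}
If $\tau\ge e^{-(1-3\eps)\sigma}$, this is Proposition \ref{Pmor} with parameter $\eps$. Otherwise, let $t'\in[t-\tau,t]$. Apply \eqref{frozen} at the level $s=(1-4\eps)\sigma$, and apply \eqref{block} at both times $t$ and $t'$. This gives
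\[
\|S_{(1+3\eps)\sigma}u(t')\|_\infty\le\sqrt{(1-\delta)\sigma}+2\sqrt{\E\eps\sigma}+1\le\sqrt\lambda-1 .
\]
By \eqref{cheb}, the set $\{|u(t')|^2>\lambda\}$ has measure at most $Ce^{-(1+3\eps)\sigma}$. Thus
\[
Q_\lambda(t')\le Q_{(1+2\eps)\sigma}(t')+C\sqrt\sigma\,e^{-\eps\sigma}.
\]
Proposition \ref{Pmor} at the level $(1+2\eps)\sigma$ completes the proof of \eqref{quiet}.

\step2 Write $D_n=S_\sigma R$, where $R=1-e^{\tau_0\Delta}$ and $\tau_0=e^{-\sigma_{n-1}}-e^{-\sigma}$. The function $\widetilde F=e^{\min(|u|^2,\lambda)}u$ belongs to $H^1_0$, and
\[
\|F-\widetilde F\|_1\le Q_\lambda,\qquad\|\nabla\widetilde F\|_1\le C\lambda e^{\lambda/2}.
\]
By \eqref{smooth}, $\|RF\|_1\le2Q_\lambda+C\sigma e^{-\eps\sigma/2}$. We may assume $I\subset[T/2,T)$, and we let $t_0$ be its left endpoint. For $t\in B_n\cap I$, Duhamel's formula and Lemma \ref{Ldisp} give
\[
\bigl\|D_nu(t)-e^{i(t-t_0)\Delta}D_nu(t_0)\bigr\|_\infty
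\le C\int_{t_0}^t\frac{\|RF(t')\|_1}{e^{-\sigma}+t-t'}\,dt'\le C_1 .
\]
In the last inequality we applied \eqref{quiet} to each of the $O(\sigma)$ dyadic ranges of $t-t'$. Set $K=C_1+2$.

\step3 Let $t_1,\dots,t_m\in B_n\cap I$ be $e^{-\sigma}$-separated. Apply \eqref{HM} with $L=1$, $V(t)=e^{i(t-t_0)\Delta}S_\sigma$ and $f=Ru(t_0)$. We have $\|f\|_2^2\le Ce^{-(1-\eps)\sigma}$, so Lemma \ref{Ldisp} yields
\[
m^2\le Ce^{-(1-\eps)\sigma}\sum_{i,l}\frac1{e^{-\sigma}+|t_i-t_l|}\le Cm\,\sigma e^{\eps\sigma}.
\]
A maximal separated set provides the required covering.
\end{proof}

\begin{proposition}\label{Pcomp}
Assume $(P_\gamma)$ and
\begin{equation}\label{level}
\limsup_{t\uparrow T}\|\nabla(u(t)-u_T)\|_2^2<4\pi\Bigl(1+\frac1\gamma\Bigr).
\end{equation}
Then $e^{2\|u(t)\|_\infty^2}$ is integrable near $T$, and $u(t)\to u_T$ strongly in $H^1_0$.
\end{proposition}

\begin{proof}
Choose $E\in[1+\gamma,1+1/\gamma)$ such that $4\pi E$ exceeds the upper limit in \eqref{level}. Put
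\[
\theta=\frac{1+\gamma}E\in(\gamma,1],\qquad\delta=\frac{\theta-\gamma}4,\qquad
\eps=\min\Bigl\{\eps_0,\frac\delta{60}\Bigr\},
\]
and take $K$ from Lemma \ref{Lrare}. We then choose, in this order, a small $\eta\in(0,1)$, a time $t_0$ close to $T$, and a large integer $N$. The constants $C$ may depend on $u_T$ and on the parameters already fixed, but not on $\eta,t_0,N$. Write $\sigma=\sigma_N$ and $U=S_\sigma u$. The triangle inequality shows that, for suitable $t_0$ and all large $N$,
\begin{equation}\label{high}
\langle-\Delta u(t),(1-S_\sigma)u(t)\rangle\le4\pi E\qquad(t_0\le t<T).
\end{equation}
Define
\[
Z(t)=\int_{|u-U|>K+1}|F|,\qquad
\Theta(t)=\int_t^T\bigl(e^{2\|U\|_\infty^2}+e^\sigma Z\bigr)dt' .
\]
The function $\Theta$ is finite and continuous, and $\Theta(T)=0$. We shall prove that, for $t_0\le t_1<T$,
\begin{equation}\label{boot}
\Theta(t_1)\le\eta\quad\Longrightarrow\quad\Theta(t_1)\le\eta/2 .
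\end{equation}
Assume the left inequality, and let $J=[t_1,T)$.

\step1 We control the low frequencies. Write $F=F(U)+G_1+G_2$, where $G_1$ is the restriction of $F-F(U)$ to $\{|u-U|\le K+1\}$. By \eqref{smooth} and \eqref{cheb},
\[
\|F(U)\|_{H^1}+e^{\sigma/2}\|G_1\|_2+e^\sigma\|G_2\|_1\le Ce^{2\|U\|_\infty^2}+e^\sigma Z .
\]
Consequently,
\begin{equation}\label{force}
\int_J\|S_sF\|_{H^1}dt\le C\eta\,e^{s-\sigma}\qquad(s\ge\sigma).
\end{equation}
Use Duhamel's formula backwards from $T$. If $t_0$ is close to $T$ and $N$ is large, it gives $\|S_su-u_T\|_{H^1}\le C\eta$ on $J$, for $s=\sigma$ and $s=\sigma+1$. Note that $U=S_{\sigma'}S_{\sigma+1}u$ for some $\sigma'\in(\sigma,\sigma+1)$. For small $\eta$, \eqref{sqrt} and Lemma \ref{Llog} therefore imply
\begin{equation}\label{low}
\|U\|_\infty\le\eps\sqrt\sigma\quad\text{on }J,\qquad
\int_Je^{2\|U\|_\infty^2}dt\le C|J|^{1/2}\le\frac\eta4 .
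\end{equation}

Let $n>N$. By \eqref{force}, $J$ can be divided into at most $Ce^{\sigma_n-\sigma}$ intervals on each of which $\|S_{\sigma_n}F\|_{L^1H^1}\le1$. Applying Lemma \ref{Llog}(i) to $S_{\sigma_n}u$ on each of them, we obtain
\[
\int_Ja_n^p\,dt\le Ce^{\sigma_n-\sigma}e^{-(1-\gamma)\sigma_{n-1}}\le Ce^{-\sigma+(\gamma+\eps)\sigma_n}.
\]
If $a_n(t)>K$, then \eqref{frozen} gives $a_n(t')\ge1$ whenever $|t'-t|\le e^{-(1+\eps)\sigma_n}$. Take a maximal $e^{-\sigma_n}$-separated set of such times $t$. It follows that $\{t\in J:a_n(t)>K\}$ is covered by intervals of length $e^{-\sigma_n}$ whose total length is at most
\begin{equation}\label{first}
e^{-\sigma+(\gamma+3\eps)\sigma_n}.
\end{equation}

\step2 We now combine several blocks. For $t\in J$ and $n\ge N$, put
\[
h_n=\|U\|_\infty+\sum_{N<k\le n}a_k\ge\|S_{\sigma_n}u\|_\infty,\qquad
A_n(t)=\{k:N<k\le n,\ a_k(t)>K\}.
\]
Let $\ell(t)$ be the first $n$ with $h_n^2>(1-\delta)\sigma_n$, or $\infty$ if there is none. By \eqref{low}, $\ell(t)>N$. For a nonempty set $A\subset\{N+1,\dots,n\}$, define
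\[
J_{n,A}=\{t\in J:\ell(t)\ge n,\ A_n(t)=A\},\qquad b=\sum_{k\in A}\eps\sigma_k .
\]
Then $J_{n,A}\subset B_k$ for every $k\in A$. We claim that
\begin{equation}\label{chain}
\int_{J_{n,A}}(1+\|F\|_1)\,dt\le\exp\bigl(-\sigma+\gamma\sigma_n-(1+\gamma)b+39\eps\sigma_n\bigr).
\end{equation}

Let $k_1=\min A$. Given $k_i<\max A$, let $k_{i+1}$ be the largest $l\in A$ with $\sigma_{k_i}<\sigma_l\le\frac65\sigma_{k_i}$. If there is no such $l$, let $k_{i+1}$ be the next element of $A$. In both cases $\sigma_{k_{i+2}}>\frac65\sigma_{k_i}$ whenever $k_{i+2}$ is defined. Hence $\sum_i\sigma_{k_i}\le12\sigma_n$.

Start with the covering \eqref{first} at the index $k_1$, and refine it successively by Lemma \ref{Lrare}. The passage from $k=k_i$ to $l=k_{i+1}$ multiplies the total length by at most
\[
\exp\bigl(3\eps\sigma_l-\min\{\sigma_l-\sigma_k,\sigma_l/6\}\bigr).
\]
In the first case of the construction the minimum is $\sigma_l-\sigma_k$, and in the second it is $\sigma_l/6\ge\eps\sigma_l$. So it is always at least $\sum_{j\in A,\,k<j\le l}\eps\sigma_j$. The final covering of $J_{n,A}$ thus has total length at most
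\[
\exp\bigl(-\sigma+\gamma\sigma_{k_1}-b+37\eps\sigma_n\bigr).
\]
Since $\sigma_{k_1}\le\sigma_n-b+\eps\sigma_n$, applying \eqref{F1} on each interval of the covering proves \eqref{chain}.

The energy bounds the amplitude in terms of the same number $b$. By \eqref{block}, \eqref{high} and Cauchy--Schwarz, $\sum_{k\in A}a_k\le\sqrt{E(b+1)}$. The other blocks contribute at most $Kn=o(\sqrt{\sigma_n})$. Hence, on $J_{n,A}$,
\begin{equation}\label{height}
h_n\le\sqrt{Eb}+2\eps\sqrt{\sigma_n},\qquad\theta h_n^2\le(1+\gamma)b+7\eps\sigma_n .
\end{equation}
In the same way,
\begin{equation}\label{empty}
A_n(t)=\emptyset\quad\Longrightarrow\quad h_n+1\le2\eps\sqrt{\sigma_n}.
\end{equation}

\step3 We show that, on $J$,
\begin{equation}\label{Z}
Z\le\sum_{n>N}e^{-\sigma-\eps\sigma_n/2}
+\sum_{n>N}\sum_{A\ne\emptyset}\mathbf 1_{J_{n,A}}(1+\|F\|_1)\,e^{\theta(h_n^2-\sigma_n)+\delta\sigma_n}.
\end{equation}
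If $n=\ell(t)$ is finite, then $A_n(t)\ne\emptyset$ by \eqref{empty}. The corresponding exponential in \eqref{Z} is at least $1$, so it suffices to use $Z\le\|F\|_1$.

Suppose that $\ell(t)=\infty$. For almost every $x$ with $|u-U|>K+1$, there is a first $n>N$ such that $|u-S_{\sigma_n}u|\le1$ at $x$. For this $n$ we have $|u(x)|\le h_n+1$ and $h_n-h_N>K$. By \eqref{cheb}, these points form a set of measure at most $Ce^{-\sigma_{n-1}}$. Thus
\[
Z\le C\sum_{n:\ h_n-h_N>K}(h_n+1)\,e^{(h_n+1)^2-\sigma_{n-1}} .
\]
Since $h_n^2\le\sigma_n$ and $\theta\le1$, each term, including the factor $C$, is at most
\[
e^{h_n^2-\sigma_n+2\eps\sigma_n}\le e^{\theta(h_n^2-\sigma_n)+\delta\sigma_n}.
\]
We use this bound when $A_n(t)\neq\emptyset$. When $A_n(t)=\emptyset$, the condition $h_n-h_N>K$ forces $n\ge N+2$, so that $\sigma_{n-1}\ge\sigma+\eps(1-\eps)\sigma_n$. By \eqref{empty}, the term is then at most $e^{-\sigma-\eps\sigma_n/2}$. This proves \eqref{Z}.

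\step4 Integrate \eqref{Z} over $J$ and insert \eqref{chain} and \eqref{height}. The terms containing $b$ cancel. There are at most $2^n$ sets $A$, and $\theta-\gamma-\delta-46\eps\ge2\delta$. Therefore
\[
e^\sigma\int_JZ\,dt\le\sum_{n>N}\bigl(|J|e^{-\eps\sigma_n/2}+2^ne^{-2\delta\sigma_n}\bigr)\le\frac\eta4
\]
for large $N$, uniformly in $t_1$. Together with \eqref{low}, this proves \eqref{boot}.

By continuity, $\Theta(t_0)\le\eta$ for all large $N$. Fatou's lemma gives $\int_{t_0}^Te^{2\|u\|_\infty^2}dt\le\eta$. Hence $F\in L^1(t_0,T;H^1_0)$, and Duhamel's formula gives the strong convergence.
\end{proof}

\section{The proofs of Theorems \ref{Tgen} and \ref{Tweak}}

We prove a statement which also applies to the disc.

\begin{theorem}\label{Tgamma}
If $\Omega$ has property $(P_\gamma)$, then Theorem \ref{Tgen} holds with $1+1/\gamma$ in place of $3$.
\end{theorem}

\begin{proof}
In the first three steps we work with \eqref{eq}. Note that $|F'(z)|\le2e^{2|z|^2}$.

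\step1 Local existence follows the scheme of \cite{CIMM}. Fix $\varphi\in H^1_0$ and let $\|u_0-\varphi\|_{H^1}\le\eta_0/4$. On $I=[-\tau,\tau]$, the set
\[
\bigl\{u:\ \|u-\varphi\|_{L^\infty(I;H^1_0)}\le\eta_0,\ \ \|[u]\|_{L^p(I)}\le R\bigr\}
\]
is complete for the $L^\infty L^2$ distance. By Lemma \ref{Llog}(ii), its elements satisfy
\[
\int_Ie^{2\|u\|_\infty^2}dt\le C_\varphi(1+R)\sqrt\tau .
\]
Take $R$ large and then $\tau$ small, both depending only on $\varphi$. By Lemma \ref{Llog}(i), the Duhamel map sends this set into itself, and it is a contraction. Its fixed point has $F(u)\in L^1H^1_0$, and so it belongs to $C(I;H^1_0)$.

\step2 Let $u$ be any solution on a compact interval. Then \eqref{bound} holds, and the upper limit in \eqref{level} vanishes at every time. Proposition \ref{Pcomp}, applied to $u(t)$ and to $\bar u(-t)$, shows that $e^{2\|u\|_\infty^2}$ is integrable. Gronwall's lemma gives, for any two solutions,
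\begin{equation}\label{lip}
\|u(t)-v(t)\|_2\le\|u(0)-v(0)\|_2\exp\Bigl|2\int_0^t\bigl(e^{2\|u\|_\infty^2}+e^{2\|v\|_\infty^2}\bigr)dt'\Bigr| .
\end{equation}
This proves uniqueness. If $u_0\in H^2\cap H^1_0$, then $\|u(h)-u_0\|_2=O(|h|)$. Taking $v=u(\cdot+h)$ in \eqref{lip}, we find that $\partial_tu$, and hence $\Delta u$, is locally bounded in $L^2$.

\step3 Let $u_0^j\to u_0$ in $H^1_0$, and let $u^j$ be the solutions from Step 1 with $\varphi=u_0$. They converge to $u$ in $L^\infty L^2$. The inequality
\[
\|u^j-u\|_\infty\le Ce^{k/2}\|u^j-u\|_2+e^{-\alpha k/2}([u^j]+[u])
\]
shows that they also converge in $L^pL^\infty$. Thus $\|F'(u^j)-F'(u)\|_\infty$ tends to zero in measure. It is bounded in $L^p(I)$, so it tends to zero in $L^1(I)$. Gronwall's lemma now gives convergence in $C(I;H^1_0)$. By compactness of the trajectory, this extends to every compact subinterval of the lifespan.

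Mass is conserved because $u\in CH^1_0\cap C^1H^{-1}$. For $v=S_ku$ we have
\[
\frac d{dt}\int\bigl(|\nabla v|^2+e^{|v|^2}\bigr)=2\re\bigl\langle F(v)-S_kF(u),\partial_tv\bigr\rangle .
\]
As $k\to\infty$, $\partial_tv$ stays bounded in $L^\infty H^{-1}$, while $F(v)-S_kF(u)\to0$ in $L^1H^1_0$ by dominated convergence. Hence the Hamiltonian is conserved.

\step4 Return to \eqref{NLS}, and suppose that the lifespan $T$ is finite. The conservation laws give \eqref{bound} for the rescaled solution, so the weak limit $u_T$ exists. The convergence is not strong, since otherwise Step 1 would extend $u$. By Proposition \ref{Pcomp} and Fatou's lemma,
\[
1+\frac1\gamma\le\limsup_{t\uparrow T}\bigl(\|\nabla u(t)\|_2^2-\|\nabla u_T\|_2^2\bigr)\le H(u_0)-H(u_T).
\]
The embedding $H^1_0\subset L^2$ is compact, so $\|u_T\|_2=\|u_0\|_2>0$, and thus $H(u_T)>0$. In particular $H(u_0)>1+1/\gamma$. Negative times are treated by time reversal.
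\end{proof}

Theorem \ref{Tgen} follows from Theorem \ref{Tgamma} and Lemma \ref{Lshort}.

\begin{proof}[Proof of Theorem \ref{Tweak}]
At each finite maximal time, restart the solution from its weak limit. Every restart lowers the Hamiltonian by at least $3$, so there are at most $H(u_0)/3$ of them. Given two maps as in the statement, take a common refinement of their partitions. They agree on the successive intervals, by uniqueness of solutions and weak continuity.
\end{proof}

\section{The disc and the proof of Theorem \ref{Tdisc}}

In this section $\Omega$ is the unit disc. We first obtain a power saving for the Schr\"odinger kernel beyond the time $1/\Lambda$.

\begin{lemma}\label{Lker}
For $0<\beta<\frac14$ there is $\kappa\in(0,\beta)$ such that
\[
\|e^{it\Delta}\Pi_\Lambda\|_{1\to\infty}\le C\Lambda^{2-\kappa/4}\qquad
\text{for }\Lambda^{-1+\beta}\le|t|\le\Lambda^{-\beta}.
\]
\end{lemma}

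\begin{proof}
Let $\kappa$ be small and $\Lambda$ large, and put $\eta=\Lambda^{-\kappa}$. Constants $C$ in exponents are absolute. The eigenfunctions are $\pi^{-1/2}f_{n,j}(r)e^{\pm in\theta}$, where $n\ge0$, $J_n(j)=0$ and $f_{n,j}(r)=J_n(jr)/|J_n'(j)|$. We must bound
\begin{equation}\label{ker}
\sum_n\Bigl|\sum_{\Lambda/2<j\le\Lambda}e^{-itj^2}f_{n,j}(r)f_{n,j}(r')\Bigr| .
\end{equation}
Each inner sum has $O(\Lambda)$ terms, and $\sum_n\sum_{j\le\Lambda}f_{n,j}(r)^2\le C\Lambda^2$ by \eqref{heat}.

\step1 We recall the Liouville--Green approximation. For $x>n$ let
\[
q=x^2-n^2,\qquad\xi=\Phi_n(x)=\sqrt q-n\arccos(n/x).
\]
The function $y=\sqrt{\pi/2}\,q^{1/4}J_n(x)$ solves $y_{\xi\xi}+(1+V)y=0$, where
\[
V=\frac{x^2(x^2+4n^2)}{4q^3},\qquad\int_\xi^\infty V\,d\xi'\le x^2q^{-3/2}.
\]
Write $y=R\cos\phi$ and $y_\xi=-R\sin\phi$. Then $\phi_\xi=1+V\cos^2\phi>0$ and $|(\log R)_\xi|\le V$. The asymptotics of $J_n$ at infinity give
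\begin{equation}\label{LG}
|\log R|+|\phi-\Phi_n(x)+\pi/4|\le2x^2q^{-3/2}.
\end{equation}
Consecutive zeros $j$ correspond to $\phi=\pi(k-\frac12)$ with consecutive integers $k$. At such a zero, $|J_n'(j)|=\sqrt{2/\pi}\,Rq^{1/4}/j$.

We also need a bound valid near and beyond the turning point. In each angular mode, the maximum principle bounds the Dirichlet heat kernel by that of the plane. With $z=r^2/(2\tau)$, this gives, for every $a\ge0$,
\begin{equation}\label{mode}
\sum_je^{-\tau j^2}f_{n,j}(r)^2\le\frac{e^{-z}I_n(z)}{4\tau}
\le\frac C{\tau\sqrt{1+z}}\,e^{z(\cosh a-1)-na}.
\end{equation}
The last inequality follows by shifting the contour by $ia$ in the formula $I_n(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{z\cos\theta+in\theta}d\theta$.

\step2 For each $r$ we replace $f_{n,j}(r)$, $\Lambda/2<j\le\Lambda$, by simpler numbers $\widetilde f_{n,j}$ such that
\begin{equation}\label{approx}
\sum_{n,j}|f_{n,j}(r)-\widetilde f_{n,j}|^2\le C\eta^{1/2}\Lambda^2 .
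\end{equation}

Suppose first that $\Lambda r\ge\eta^{-4}$. Set $\widetilde f_{n,j}=0$ if $n>(1-\eta)jr$. To estimate these modes, use \eqref{mode} with
\[
z=\eta(\Lambda r)^2,\qquad n_*=\min(n,\Lambda r),\qquad a=n_*/z .
\]
Then $a\le1$ and $za^4\le1$. For the discarded modes, both $\tau j^2$ and $z(\cosh a-1)$ are at most $n_*^2/(2z)+C$. Their contribution to \eqref{approx} is therefore at most
\[
C\sqrt z\,r^{-2}\sum_ne^{-(n-n_*)a}\le C\eta^{1/2}\Lambda^2 .
\]
For the other modes, take
\[
\widetilde f_{n,j}=r^{-1/2}\Bigl(1-\frac{n^2}{j^2}\Bigr)^{-1/4}\Bigl(1-\frac{n^2}{j^2r^2}\Bigr)^{-1/4}
\cos\Bigl(\Phi_n(jr)-\frac\pi4\Bigr).
\]
The amplitude is monotone in $j$ and at most $(\eta r)^{-1/2}$. By \eqref{LG}, the error is $O(\eta^{5/2}(\eta r)^{-1/2})$. There are $O(\Lambda^2r)$ such modes, so \eqref{approx} holds.

Suppose next that $\Lambda r<\eta^{-4}$. Set $\widetilde f_{n,j}=0$ for $n>\eta^{-9}$. These modes are negligible by \eqref{mode} with $\tau=\Lambda^{-2}$ and $a=1$. For $n\le\eta^{-9}$, take
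\[
\widetilde f_{n,j}=\sqrt{\pi/2}\;j\,(j^2-n^2)^{-1/4}J_n(jr).
\]
The relative error is $O(1/\Lambda)$, so \eqref{approx} holds again. Since $|J_n|,|J_n'|\le1$, the supremum and the total variation of this function of $j$ are $O(\Lambda^{1/2}\eta^{-4})$.

In both cases, the retained zeros for a given $n$ are those in an interval on which $n\le(1-\eta)j$. On that interval, $\widetilde f_{n,j}$ is a sum of at most two terms $A_n(j)e^{i\psi_n(j)}$, with
\begin{equation}\label{BV}
|\psi_n'|\le1,\qquad|\psi_n''|\le\Lambda^{-1+C\kappa},\qquad
\sum_n\bigl(\sup|A_n|+\operatorname{Var}A_n\bigr)^2\le\Lambda^{1+C\kappa}.
\end{equation}

\step3 Let $\psi$ be the sum of two phases as in \eqref{BV}. We claim that every sum over consecutive retained zeros satisfies
\begin{equation}\label{exp}
\Bigl|\sum_je^{-itj^2+i\psi(j)}\Bigr|\le\Lambda^{1-\beta/4+C\kappa}.
\end{equation}
Define $\zeta$ by $\Phi_n(\zeta(k))=\pi(k-\frac14)$. Since $\Phi_n'(x)=(1-n^2/x^2)^{1/2}$, \eqref{LG} gives $j=\zeta(k)+O(\Lambda^{-1+C\kappa})$. Replacing $j$ by $\zeta(k)$ changes each term by $O(\Lambda^{-\beta+C\kappa})$. With $s=n/\zeta$, differentiation gives
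\[
(\zeta^2)''=2\pi^2\,\frac{1-2s^2}{(1-s^2)^2},\qquad(\psi\circ\zeta)''=O(\Lambda^{-1+C\kappa}).
\]
The integers $k$ with $|1-2s^2|\le\Lambda^{-\beta/4}$ form an interval of length $O(\Lambda^{1-\beta/4})$, which we estimate trivially. At most two intervals remain. If $\kappa$ is small, the second derivative of the phase has modulus between $\rho=|t|\Lambda^{-\beta/4}$ and $h\rho$ on each of them, where $h=\Lambda^{\beta/4+C\kappa}$. Van der Corput's test \cite[Theorem 5.9]{Ti} bounds such a sum of length $O(\Lambda)$ by
\[
C\bigl(h\Lambda\rho^{1/2}+\rho^{-1/2}\bigr)\le C\bigl(\Lambda^{1-3\beta/8+C\kappa}+\Lambda^{1/2}\bigr).
\]
This proves \eqref{exp}.

By Cauchy--Schwarz and \eqref{approx}, replacing $f$ by $\widetilde f$ at both radii changes \eqref{ker} by $O(\eta^{1/4}\Lambda^2)$. Summation by parts, \eqref{BV} and \eqref{exp} bound the new sum by $\Lambda^{2-\beta/4+C\kappa}$. We conclude by taking $\kappa$ small compared with $\beta$.
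\end{proof}

\begin{proposition}\label{Pdisc}
The disc has property $(P_\gamma)$ for every $\gamma\in(0,\frac12]$.
\end{proposition}

\begin{proof}
Take $\beta=\gamma/3$, let $\kappa$ be given by Lemma \ref{Lker}, and put $c=\kappa/16$. Let $v=e^{it\Delta}\Pi_\Lambda f$, with $\|f\|_2=1$ and $\Lambda$ large, and set
\[
B=\{t\in[0,1]:\|v(t)\|_\infty\ge\Lambda^{1-c}\}.
\]
Suppose that $m$ points of $B$ are $\Lambda^{-1+\beta}$-separated and lie in an interval of length $\Lambda^{-\beta}$. By \eqref{HM} and Lemma \ref{Lker},
\[
m^2\Lambda^{2-2c}\le Cm\Lambda^2+Cm^2\Lambda^{2-4c}.
\]
Hence $m\le C\Lambda^{2c}\le C\Lambda^\beta$, and $B$ is covered by $C\Lambda^{3\beta}$ intervals of length $1/\Lambda$. For $p\ge\max(10,2/c)$, Lemma \ref{Lshort} gives
\[
\int_0^1\|v\|_\infty^p\,dt\le\Lambda^{p-pc}+C\Lambda^{3\beta}\Lambda^{p-2}\le C\Lambda^{p-2+2\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdisc}]
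Given $u_0$, choose $\gamma$ with $H(u_0)<1+1/\gamma$, and apply Proposition \ref{Pdisc} and Theorem \ref{Tgamma}.
\end{proof}

\section{Appendix. Proof of the dispersive estimate in Lemma \ref{Ldisp}}

\begin{proof}
Fix an interior point $y$. Choose a chart of fixed size around $y$ in which the metric at $y$ is the identity matrix. If $y$ is close to the boundary, use boundary normal coordinates $\{x_2\ge0\}$ with $x_1$ suitably rescaled, and put $y^*=(y_1,-y_2)$. Let $\chi$ be a cutoff in the chart which equals $1$ near $y$. All these choices can be made with bounds uniform in $y$.

For $z=\tau+it$ with $\tau>0$ and $|z|\le2$, define
\[
G_z(x)=\frac{e^{-|x|^2/(4z)}}{4\pi z},\qquad
W_z(x)=\chi(x)\bigl(G_z(x-y)-G_z(x-y^*)\bigr).
\]
The second term is omitted in an interior chart. Then $W_z$ vanishes on $\partial\Omega$, $\|W_z\|_\infty\le C/|z|$, and $W_\tau\to\delta_y$ as $\tau\downarrow0$.

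Let $R_z=(\partial_z-\Delta)W_z$. The principal coefficients of $\Delta$ differ from the Euclidean ones by $O(|x-y|)$, and $|x-y|\le|x-y^*|$. So $|R_z|$ is bounded by a constant times the sum of two translates of $|x||\nabla^2G_z|+|\nabla G_z|+|G_z|$. Since $\||x|^kG_z\|_2\le C_k(|z|/\sqrt\tau)^k\tau^{-1/2}$, we have
\[
\|R_z\|_2\le C|z|\tau^{-2}.
\]
For real $z=\tau$, direct integration also gives $\|R_\tau\|_1\le C\tau^{-1/2}$.

Let $p_z$ be the kernel of $e^{z\Delta}$. Apply Duhamel's formula first along the segment $[0,\tau]$, and then along $[\tau,\tau+it]$, where the evolution is unitary. We find
\[
\|W_z-p_z(\cdot,y)\|_2\le C\int_0^\tau\frac{ds}{\sqrt{(\tau-s)s}}+C|t||z|\tau^{-2}\le C|z|^2\tau^{-2}.
\]
The operator $e^{\tau\Delta}$ contracts $L^\infty$ and maps $L^2$ to $L^\infty$ with norm $O(\tau^{-1/2})$. Hence
\[
\|p_{2\tau+it}(\cdot,y)\|_\infty\le C|z|^{-1}+C|z|^2\tau^{-5/2}.
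\]
If $2\tau\le1$ and $|t|\le(2\tau)^{5/6}$, then $|z|^3\le C\tau^{5/2}$, and the right side is at most $C/|z|$. Replacing $2\tau$ by $\tau$ proves the lemma.
\end{proof}

\end{document}
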